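\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Non-singular solutions with cusped limits]
{Non-singular solutions to the normalized Ricci flow with prescribed cusped limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

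\begin{abstract}
We prove that, in every dimension $n\ge 3$, every Einstein manifold with asymptotically hyperbolic cusps is the long time limit of a non-singular solution to the normalized Ricci flow on a closed manifold. The closed manifold may be any affine gluing of the cusps in pairs, and no stability of the Einstein metric is assumed. If the pieces are hyperbolic, the flow finds them from an open set of initial metrics. In dimension $4$ we also treat complex hyperbolic cusps in the presence of an involution. This gives a non-singular solution on a simply connected closed $4$-manifold which splits into two non-compact K\"ahler--Einstein manifolds. Hence Hamilton's theorem on the incompressibility of cusps is false in dimension $4$.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed $n$-manifold. A solution to the normalized Ricci flow
\begin{equation}\label{nrf}
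\frac{\partial}{\partial t}g=-2Ric+\frac{2r}{n}g,
\end{equation}
where $r$ is the mean value of the scalar curvature, is {\it non-singular} if it is defined for all $t\ge0$ and has uniformly bounded curvature.

Hamilton \cite{H2} showed that a non-singular solution on a $3$-manifold collapses, converges to a space form, or develops complete hyperbolic pieces of finite volume. In the last case he proved that the cusp tori are incompressible in $M$. Conversely, by the work of Perelman \cite{P} and Bamler \cite{Ba2}, every closed $3$-manifold glued from hyperbolic pieces along their cusps carries a non-singular solution converging to these pieces.

Fang, Zhang and Zhang \cite{FZZ} extended Hamilton's list to all dimensions. Their last alternative, (1.1.5) in \cite{FZZ}, is pointed convergence to a complete non-compact Einstein manifold of negative scalar curvature. Bamler \cite{Ba3} later obtained a thick-thin decomposition with no curvature assumption. These theorems restrict what the flow may do. They leave open which non-compact Einstein manifolds occur as limits, and whether the cusps are incompressible. For $n\ge4$ we have found no example of (1.1.5) in the literature other than products with $3$-dimensional solutions, and none at all for $n=4$.

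We answer the first question for ends modelled on hyperbolic cusps, and we answer the second in the negative. It is convenient to use the equation
\begin{equation}\label{flow}
\frac{\partial}{\partial\tau}g=-2Ric-g .
\end{equation}
If $g(\tau)$ solves (\ref{flow}), then $t\,g(\log t)$ is an unnormalized Ricci flow. It is of Type III exactly when $g(\tau)$ has bounded curvature.

We consider two types of cusps $[0,\infty)\times F$. In the {\it real type}, $N=\R^{n-1}$ with $n\ge3$, and $F$ is a closed flat manifold; we write $\fh$ for the Lie algebra $\fn$ of $N$ and put $\fz=0$. In the {\it complex type}, $n=4$, $N$ is the Heisenberg group and $F$ is a quotient of $N$ by a lattice; we write $\fn=\fh\oplus\fz$, where $\fz$ is the center. The cusp metric is
\begin{equation}\label{cusp}
g_C=ds^2+e^{-2\alpha s}G_{\fh}+e^{-4\alpha s}G_{\fz},
\end{equation}
with left invariant $G_\fh$, $G_\fz$. Here $\alpha^2=\frac1{2(n-1)}$ in the real type. In the complex type $\alpha^2=\frac1{12}$, and $|[e_1,e_2]|^2=\frac13$ for an orthonormal basis of $\fh$. Then $g_C$ is real, respectively complex, hyperbolic and $Ric=-\frac12g_C$. In the complex type, a {\it half-turn} is an affine involution of $F$ whose linear part is $-1$ on $\fh$ and $+1$ on $\fz$.

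\begin{definition}\label{def}
An {\it Einstein manifold with cusps} is a complete, non-compact, possibly disconnected manifold $(Y,g_Y)$ with $Ric=-\frac12g_Y$ which, outside a compact set, is a finite union of ends $[0,\infty)\times F$ of one type, on each of which
$$|\nabla^r(g_Y-g_C)|\to0\quad\text{as } s\to\infty,\quad\text{for all } r\ge0 .$$
In the complex type we also require an isometric involution $\iota$ of $Y$ which acts on each end as the identity times a half-turn. In the real type we put $\iota=\mathrm{id}$. A {\it closing} of $Y$ is a closed connected manifold obtained by truncating the ends and identifying the boundary components in pairs, by affine diffeomorphisms commuting with $\iota$.
\end{definition}

For instance, the double of a connected $Y$ is a closing of $Y\sqcup Y$. Our main result is the following.

\begin{theorem}\label{main}
Let $(Y,g_Y)$ be an Einstein manifold with cusps and let $M$ be any closing of $Y$. Then (\ref{flow}) has a solution $g(\tau)$, $\tau\in[0,\infty)$, on $M$ such that
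\begin{itemize}
\item[(1.2.1)] the curvature of $g(\tau)$ is uniformly bounded;
\item[(1.2.2)] there are embeddings $\Phi_\tau$ into $M$ of compact sets exhausting $Y$, such that $\Phi_\tau^*g(\tau)\to g_Y$ smoothly on compact sets;
\item[(1.2.3)] the complement of the image of $\Phi_\tau$ consists of necks $(0,1)\times F$, one for each glued pair of ends, and $\Vol(M,g(\tau))\to\Vol(Y,g_Y)$.
\end{itemize}
Rescaled to constant volume, $g(\tau)$ is a non-singular solution to (\ref{nrf}). If $g_Y$ is real or complex hyperbolic, the conclusion holds for a non-empty open set of $\iota$-invariant initial metrics.
\end{theorem}

The metric $g_Y$ is allowed to be unstable and to have obstructed deformations. For hyperbolic pieces, the theorem says that the Ricci flow detects the geometric decomposition in every dimension.

\begin{corollary}\label{hyp}
Let $M$ be a closed manifold of dimension $n\ge3$ glued from finite volume real hyperbolic manifolds by affine identifications of their cusps. Then for a non-empty open set of initial metrics the normalized Ricci flow is non-singular and converges, with no loss of volume, to the disjoint union of the hyperbolic pieces.
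\end{corollary}

With torus cusps these are the purely hyperbolic graph manifolds of \cite{FLS}. In dimension $4$ they have no Einstein metrics, by Di Cerbo \cite{Di}. So the class of manifolds in the Hitchin--Thorpe type inequality of \cite{FZZ} is strictly larger than the class of Einstein manifolds and solitons, even when collapsing is excluded.

\begin{corollary}\label{noE}
There are closed $4$-manifolds with $\chi>0$ which admit neither an Einstein metric nor a shrinking Ricci soliton, but admit non-singular solutions that do not collapse.
\end{corollary}

Applied to a K\"ahler--Einstein surface, Theorem \ref{main} shows that the topological part of Hamilton's theorem does not survive in dimension $4$.

\begin{theorem}\label{sc}
There is a closed simply connected $4$-manifold, homeomorphic to $\#98(S^2\times S^2)$, with a non-singular solution which converges, with no loss of volume, to two copies of a complete non-compact K\"ahler--Einstein surface. The cross-sections of the cusps are nilmanifolds, and their fundamental groups map trivially to that of the $4$-manifold.
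\end{theorem}

The difficulty in Theorem \ref{main} is that the necks are not close to Einstein at any time, so that the stability theory of cusped hyperbolic manifolds \cite{Ba1} does not apply. One also has to see why a neck keeps getting thinner, because for $n=2$ it does not. We make no attempt to describe the necks precisely. We bound their curvature and the lengths of their short loops. We then prove a Liouville theorem for ancient solutions with hypersurface symmetry, which forces the Einstein region to advance into the neck at a definite speed. The neck then acts on $Y$ as an exponentially small error in $L^2$.

Several ingredients are borrowed. The passage to symmetric limits of collapsed flows follows Lott \cite{Lo}. The estimates for the second fundamental form of the orbits go back to Hamilton \cite{H1} and Lott--Sesum \cite{LS}; Type III bounds for nilpotent bundles over a circle were recently proved by Wood \cite{W}. Lemma \ref{waist} is a version of Hamilton's area estimate for minimal surfaces. The neutral and unstable modes are removed by a topological argument of Wa\.zewski type, as in \cite{St}. Immortal solutions with orbifold limits were constructed by gluing in \cite{DO}.

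We say nothing about arbitrary initial metrics. The involution is used only to simplify the symmetric limits, and we expect the following.

\begin{conjecture}
Theorem \ref{main} holds for cusps of complex type without the involution $\iota$.
\end{conjecture}

The paper is arranged as follows. Solutions with hypersurface symmetry are studied in \S2, and in \S3 they are shown to arise as limits of thin necks. Theorem \ref{main} is proved in \S4. The corollaries and Theorem \ref{sc} are proved in \S5.

\section{Solutions with hypersurface symmetry}

All solutions below are solutions to (\ref{flow}), and $\square=\partial_\tau-\Delta$. On complete solutions of bounded curvature we freely use Shi's estimates, the conjugate heat kernel, the maximum principle for functions of at most exponential growth \cite{Ch}, and uniqueness \cite{CZ}. We put $k=\dim\fh$. We also put $H_0=(n-1)\alpha$ in the real type and $H_0=4\alpha$ in the complex type. Thus $k\ge2$, $\alpha\le\frac12$, $H_0\ge1$, and the cross-sections of $g_C$ have volume proportional to $e^{-H_0s}$.

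\begin{definition}
Let $N'$ be a simply connected Lie group whose Lie algebra $\fn'=\fh\oplus\fz$ is either $\fn$ or the abelian algebra on the same vector space. A {\it model solution} is a complete solution of bounded curvature on $\R\times N'$ of the form
$$g=\varphi(x,\tau)^2dx^2+G(x,\tau),$$
where $G=G_\fh\oplus G_\fz$ is left invariant. It is {\it ancient} if it is defined on an interval $(-\infty,\tau_*]$.
\end{definition}

A prime denotes the derivative along the unit normal $\nu=\varphi^{-1}\partial_x$. With respect to fixed bases of $\fh$ and $\fz$, set
$$B=\tfrac12G^{-1}G',\quad H=\tr B,\quad a=\tfrac1{2k}\log\det G_\fh,\quad v=\tfrac12\log\det G .$$
In the Heisenberg case let $q=|[e_1,e_2]|^2$, with $e_1,e_2$ orthonormal in $\fh$. Otherwise let $q=0$. Let $\Theta$ be $-1$ on $\fh$ and $+1$ on $\fz$. Then $\Delta u=u''+Hu'$ for invariant functions $u$, and
\begin{equation}\label{ric}
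Ric(\nu,\nu)=-H'-|B|^2,\qquad Ric|_{\fn'}=-B'-HB+\tfrac q2\Theta .
\end{equation}
The Riccati equation $B'+B^2=-R(\cdot,\nu)\nu$ holds on a complete line. Hence $B$ and $B'$ are bounded, and by the Gauss equation so is $q$.

\begin{lemma}\label{evol}
On a model solution, for invariant $u$ and $0\ne X\in\fh$,
\begin{gather*}
\square(u')=(\square u)'+(\tfrac12-|B|^2)u',\qquad
\square a=\tfrac q2-\tfrac12,\qquad \square v=\tfrac q2-\tfrac{n-1}2,\\
\square\log|X|\le\tfrac q2-\tfrac12,\qquad
\square|B|^2\le|B|^2-2|B|^4 .
\end{gather*}
In the Heisenberg case, $\square\log q=1-3q$.
\end{lemma}

\begin{proof}
By (\ref{ric}) the flow equation reads
$$\partial_\tau\log\varphi=H'+|B|^2-\tfrac12,\qquad
S:=\tfrac12G^{-1}\partial_\tau G=B'+HB-\tfrac q2\Theta-\tfrac12 .$$
The first equation gives the formula for $\square(u')$. Traces of the second give $\square a$ and $\square v$, and also $\square\log q$, since $\log q=2v-8a+\mathrm{const}$. Moreover
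$$\square\log|X|=\tfrac q2-\tfrac12-2\,\frac{|BX|^2|X|^2-G(BX,X)^2}{|X|^4}.$$
Finally $\partial_\tau B=S'+2[B,S]-(H'+|B|^2-\frac12)B$ and $q'=2q\tr(B\Theta)$. As $B'$ is self-adjoint, we get
$$\square|B|^2=-2|B'|^2-2q\,(\tr B\Theta)^2+|B|^2-2|B|^4 .\qedhere$$
\end{proof}

\begin{lemma}\label{apriori}
There is $K_0=K_0(n)$ such that a model solution defined on $[\tau-\theta,\tau]$ satisfies, at time $\tau$,
$$q\le\frac1{3(1-e^{-\theta})},\qquad|B|^2\le\frac1{2(1-e^{-\theta})},\qquad|Rm|\le\frac{K_0}{1-e^{-\theta}} .$$
An ancient model solution has $q\le\frac13$, $|B|^2\le\frac12$ and $R\ge-\frac n2$.
\end{lemma}

\begin{proof}
The bounds for $q$, $|B|^2$ and $R$ follow from the maximum principle, using Lemma \ref{evol} and $\square R\ge\frac2nR^2+R$.

For the curvature, pass to the unnormalized flow with time $t$ starting at $0$. Then $q,|B|^2\le1/t$. Let $Q=\sup t|Rm|$, suppose that $Q$ is large, and choose a point with $t|Rm|\ge Q/2$. At that time $|\nabla Rm|\le C(Q/t)^{3/2}$, by Shi's estimates. By the Gauss and Codazzi equations, all components of $Rm$ other than $R(\cdot,\nu,\nu,\cdot)$ are $O(1/t)$. So $|R(e,\nu,\nu,e)|\ge cQ/t$ for a parallel unit field $e$ along a normal segment of length $c(t/Q)^{1/2}$. Integrating the Riccati equation over this segment gives $Q^{1/2}\le C(1+Q^{-1/2})$. Hence $Q\le C(n)$.
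\end{proof}

The next lemma is the reason why necks become thin. It is false for $n=2$.

\begin{lemma}\label{waist}
Suppose that on an ancient model solution $v\to+\infty$ as $x\to\pm\infty$, at some time. Then $\min v(\cdot,\tau)\ge\frac14|\tau|-C$ as $\tau\to-\infty$.
\end{lemma}

\begin{proof}
Since $\partial_\tau v$ is bounded, $v$ attains its minimum at every time. At a minimum $H=v'=0$, so $-\frac n2\le R=-2H'-|B|^2-\frac q2$. Therefore
$$\partial_\tau v=H'+\frac q2-\frac{n-1}2\le\frac q4-\frac{n-2}4\le-\frac14 .$$
The last step uses that $q=0$ unless $n=4$.
\end{proof}

We can now prove the Liouville theorem. Put $T_0=36+4H_0$.

\begin{proposition}\label{liouville}
Let $g$ be an ancient model solution with $N'=N$ and $\tau_*\ge0$, and let $T\ge T_0$. Suppose that there are a constant $C_0$ and an inner product $G_*$ on $\fh$ of determinant one with the following property. For every integer $j\ge0$, at time $-jT$ and at all points where $a>\alpha j+C_0$,
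\begin{equation}\label{H}
a'<0,\qquad|a'+\alpha|+|e^{-2a}G_\fh-G_*|+|\log3q|\le C_0e^{\alpha j-a},
\end{equation}
where the term $|\log 3q|$ is omitted in the real type. Then $g$ is the static solution $(\R\times N,g_C)$.
\end{proposition}

\begin{proof}
We first prove the following claim. {\it Let $u$ be an invariant function such that $u'$ and $\square u$ are bounded, $\square u\le0$, and $u\le Ce^{-j}$ on $\{a>(\alpha+1)j\}$ at time $-jT$ for all large $j$. Then $u\le0$.}

Fix a point $(p,\tau_1)$ and let $\mu_\tau$, $\tau<\tau_1$, be the conjugate heat kernel measures based there. They are probability measures, and $\frac d{d\tau}\int f\,d\mu_\tau=\int\square f\,d\mu_\tau$. By Lemmas \ref{evol} and \ref{apriori} we have $\square a\le-\frac13$ and $(a')^2\le|B|^2/k\le\frac14$. So $\square e^{-a}\ge\frac1{12}e^{-a}$, and $\int e^{-a}d\mu_\tau\le Ce^{\tau/12}$. As $T\ge36$,
$$\mu_{-jT}\{a\le(\alpha+1)j\}\le Ce^{-j}.$$
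From $\square u^2=2u\square u-2(u')^2$ we get $\|u\|_{L^2(\mu_\tau)}\le C(1+|\tau|)$. Hence
$$u(p,\tau_1)\le\int u\,d\mu_{-jT}\le Ce^{-j}+C(1+jT)e^{-j/2}\longrightarrow0 ,$$
which proves the claim.

Apply the claim to $u=\log|X|-a-\frac12\log G_*(X,X)$ for each $X\in\fh$. It gives $e^{-2a}G_\fh\le G_*$, and equality holds because the determinants agree. In the complex type apply it to $u=-\log3q$, for which $\square u=3q-1\le0$. It gives $q\equiv\frac13$.

It follows that $B$ equals $a'$ on $\fh$ and $2a'$ on $\fz$. With $z=-a'/\alpha$ we have $|B|^2=\frac12z^2$, so $|z|\le1$. Also $\square a=-\vartheta$, where $\vartheta=\frac12$ in the real type and $\vartheta=\frac13$ in the complex type. By Lemma \ref{evol},
$$\square z=\tfrac12z(1-z^2).$$
Let $b=1/(\sqrt2\alpha)$ and $y=-ze^{ba}$. Since $b^2(a')^2=\frac12z^2$, a direct computation gives
$$\square y+2ba'y'=(\tfrac12-b\vartheta)\,y .$$
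Here $b\vartheta$ is $\frac12\sqrt{n-1}$ or $\frac13\sqrt6$, so $\frac12-b\vartheta<-\frac15$. At time $-jT$ the function $y$ can be positive only where $a\le\alpha j+C_0$, so $y\le Ce^{j/\sqrt2}$. The maximum principle gives $y(\cdot,\tau)\le Ce^{j/\sqrt2}e^{-(\tau+jT)/5}$. Letting $j\to\infty$, we obtain $z\ge0$.

Now $\square(1-z)\le0$, and the claim gives $z\equiv1$. So every time slice has the form (\ref{cusp}). In particular it is Einstein, and the solution is static.
\end{proof}

\section{Limits of thin necks}

Let $\cN=[0,1]\times F$ with $F=\Gamma\backslash N$ for a lattice $\Gamma$. If $F$ is a flat manifold other than a torus, everything we say about a neck is to be applied to its canonical finite cover with torus cross-section. This is harmless, since all our constructions commute with deck transformations. In the complex type, $\iota$ is an involution of $\cN$ which preserves each boundary component and is homotopic to a half-turn.

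Let $\Gamma_\fz=\Gamma\cap\exp\fz$, and fix a basis $\gamma_1,\dots,\gamma_k$ of $\Gamma/\Gamma_\fz\cong\Z^k$. For $\gamma\in\Gamma/\Gamma_\fz$, let $\ell_\gamma(x,\tau)$ be the least $g(\tau)$-length of a loop in $\cN$ at $x$ representing $\gamma$. Put $\ell=\max_j\ell_{\gamma_j}$.

We use the fibration theorem in the following form (\cite{F}, \cite[\S\S2--4]{CFG}). Suppose that $n$-manifolds $(M_i,g_i)$, with uniform bounds on the curvature and each of its derivatives, converge in the pointed Gromov--Hausdorff sense to a space of dimension $d$. Then an open dense subset of the limit is a smooth manifold. Over any relatively compact smooth open subset, the approximations may be taken to be fibrations whose fibers are connected infranilmanifolds of dimension $n-d$ and of diameter tending to zero. Moreover, there are metrics $\bar g_i$, invariant under the local action of the nilpotent group along the fibers, with $g_i-\bar g_i\to0$ in every $C^r$.

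\begin{lemma}\label{neck}
Let $g_i(\tau)$ be $\iota$-invariant solutions on $\cN$, defined on time intervals containing $0$, with uniform bounds on the curvature and each of its derivatives. Let $x_i\in\cN$. Suppose that at time $0$ we have $d(x_i,\partial\cN)\to\infty$ and $\sup_{B(x_i,r)}\ell\to0$ for every $r$. Then, for a subsequence:
\begin{itemize}
\item[(i)] at time $0$, $x_i$ lies on a connected hypersurface which separates the two components of $\partial\cN$ and whose diameter tends to zero, and $\Vol B(x_i,2)\le\ell(x_i,0)$;
\item[(ii)] the lifts of $g_i(\tau)$ to the universal cover, based at lifts of $x_i$, converge smoothly to a model solution on $\R\times N'$, and the deck groups converge to $N'$;
\item[(iii)] if $\gamma\ne0$ and $\eps_i$ is comparable to $\ell_\gamma(x_i,0)$, then $\eps_i^{-1}\log\gamma$ converges modulo $\fz$ to some $0\ne X_\gamma\in\fh$, and $\ell_\gamma/\eps_i\to|X_\gamma|$ locally uniformly in space and time.
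\end{itemize}
\end{lemma}

\begin{proof}
The limit of $(\cN,g_i(0),x_i)$ is non-compact, so its dimension $d$ is positive. Let $F_i$ be the fiber over a smooth point. Short loops generate a subgroup of finite index in $\Gamma$, so the image of $\pi_1(F_i)\to\Gamma$ has Hirsch length $n-1$. Hence $d=1$. The kernel is then finite, and so trivial. Thus $F_i$ is a nilmanifold, and its class in $H_{n-1}(\cN)\cong\Z$ is, up to sign, the index of $\pi_1(F_i)$ in $\Gamma$. A connected embedded hypersurface has zero or primitive class. Therefore $\pi_1(F_i)=\Gamma$, and $F_i$ separates the two components of $\partial\cN$. Both sides of $F_i$ reach arbitrarily far, so the limit is $\R$ and not a half-line.

By the fibration theorem, $x_i$ has a neighborhood $(-r_i,r_i)\times\Gamma\backslash N$, with $r_i\to\infty$, on which $g_i(0)$ is asymptotic to an invariant metric $dx^2+G_i(x)$. The Riccati and Gauss equations bound the second fundamental forms and the structure constants. Take exponential coordinates on $N$ for a $G_i(0)$-orthonormal basis, with last vector in $\fz$ in the complex type. In these coordinates the group laws and the metrics subconverge smoothly, and then so do the solutions. The lattice becomes dense. So the limit solution is invariant under the limit group $N'$ at all times.

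We check that it has the required form. In the real type the mixed Ricci curvature $Ric(\nu,\cdot)$ vanishes on the orbits, so $\partial_x$ stays normal. Consider the complex type. The fiber through $x_i$ and its image under $\iota$ both separate, and they have the same distance from a component of $\partial\cN$. Hence $d(x_i,\iota x_i)\to0$. So suitable lifts of $\iota$ converge to an isometry of the limit solution which fixes the line $\R\times\{e\}$ and normalizes $N'$. These lifts act on $\Gamma$ by automorphisms equal to $+1$ on $\fz$ and $-1$ on $\fn/\fz$. The same is then true of the limit automorphism of $\fn'$, which preserves every $G(x,\tau)$. Its $(-1)$-eigenspace $\fh$ is orthogonal to $\fz$ and to $\partial_x$ at all times. By the Codazzi equation $Ric(\nu,Z)=0$ for central $Z$, so $\partial_x$ also stays orthogonal to $\fz$. This proves (ii).

Represent $\gamma$ by the element $\hat\gamma_i\in\Gamma$ of least displacement at the base point. In the complex type, its commutator with a short representative of some $\gamma_j$ is a non-trivial element of $\Gamma_\fz$ of length $O(\eps_i\ell)=o(\eps_i)$. So $\Gamma_\fz$ is $o(\eps_i)$-dense in the center. Therefore $\eps_i^{-1}\log\hat\gamma_i$ subconverges to a vector $X_\gamma\neq 0$ orthogonal to $\fz$. Near $(x,e)$, the least displacement of the coset $\hat\gamma_i\Gamma_\fz$ is $\eps_i(|X_\gamma|+o(1))$. This proves (iii). Finally, the fibers near $x_i$ have volume $O(\ell^k)=o(\ell)$, which completes the proof of (i).
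\end{proof}

\section{Proof of Theorem 1.2}

Put $s=0$ off the ends of $Y$, and let $Y_L=\{s\le L\}$. Norms and derivatives on $Y$ refer to $g_Y$, and $\|\cdot\|$ is the $L^2$ norm. The letter $C$ denotes constants depending only on $Y$ and the gluing maps. We have
\begin{equation}\label{vol}
\Vol\{s\ge L\}\le Ce^{-H_0L},\qquad\Vol B(y,1)\ge C^{-1}e^{-H_0s(y)} .
\end{equation}

Let $P=\nabla^*\nabla-2\mathring R$ be the Einstein operator, acting on $\iota$-invariant symmetric $2$-tensors in $L^2$. Our sign convention is $\mathring Rg_Y=Ric$. The operator $P$ is self-adjoint and bounded below.

\begin{lemma}\label{spec}
The sum $\cE$ of the eigenspaces of $P$ with eigenvalue $\le0$ has finite dimension, and $P\ge\lambda>0$ on $\cE^\perp$. If $g_Y$ is real or complex hyperbolic, then $\cE=0$.
\end{lemma}

\begin{proof}
Koiso's Weitzenb\"ock formula \cite[\S12.H]{Be} gives
$$(Ph,h)\ge\int\big(\tfrac12|h|^2-\langle\mathring Rh,h\rangle\big)$$
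for compactly supported $h$. For $g_C$ the largest eigenvalue of $\mathring R$ is $\alpha^2\le\frac14$ in the real type and $4\alpha^2=\frac13$ in the complex type. So $P\ge\frac16$ if $g_Y$ is hyperbolic. In general $P\ge\frac17$ on tensors supported outside a compact set, and hence the essential spectrum lies in $[\frac17,\infty)$.
\end{proof}

Let $\Pi$ be the orthogonal projection to $\cE$. Fix a linear map $I$ from $\cE$ to smooth, compactly supported, $\iota$-invariant tensors such that $\Pi I=\mathrm{id}$.

We shall choose constants in the following order: first $K$ and $\eta$; then $T\ge T_0$; then $\Lambda$, $\delta$ and $A$; and finally a large integer $L_0$. Constants denoted by $C_T$ may also depend on $T$. Put
$$L_j=L_0+j,\qquad\eps_j=\delta e^{-H_0L_j/2}.$$

Write $M$ as the union of $Y_{2L_0}$ and a cylinder $[0,1]\times F$ for each glued pair of ends. Define a metric $g_{L_0}$ as follows. It equals $g_Y$ on $Y_{2L_0-1}$, and it is interpolated to $g_C$ on $Y_{2L_0}\setminus Y_{2L_0-1}$. On each cylinder it is
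$$du^2+e^{-4\alpha L_0}G_\fh(u)+e^{-8\alpha L_0}G_\fz(u),$$
where $G(u)$ is a fixed path of invariant metrics joining the two cusp metrics smoothly. Such a path exists because the gluing maps are affine and preserve $\fh\oplus\fz$. The local isometry type of the cylinders does not depend on $L_0$. So the curvature of $g_{L_0}$ and its derivatives are bounded independently of $L_0$. Our initial metrics are
\begin{equation}\label{init}
g(0)=g_{L_0}+\eps_0I\xi+p,\qquad\xi\in\cE,\quad|\xi|\le\eta,\quad\|p\|_{C^{L_0}}<e^{-L_0}\eps_0 ,
\end{equation}
where $p$ is $\iota$-invariant.

\begin{definition}
A {\it chain of length $m$} consists of a solution $g(\tau)$ on $M\times[0,mT]$ with initial metric (\ref{init}), and of $\iota$-equivariant embeddings $\phi_j:Y_{L_j}\to M$, $0\le j\le m$, with $\phi_0$ the inclusion. We call the components of $\phi_j(\partial Y_{L_j})$ the {\it fronts} of $\phi_j$. Writing $h_j=\phi_j^*g(jT)-g_Y$, we require:
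\begin{itemize}
\item[(a)] $|Rm|<K$ on $M\times[0,mT]$;
\item[(b)] $\|h_j\|_{L^2(Y_{L_j})}\le\eps_j$, and $|\nabla^rh_j|\le\eps_je^{H_0s/2}$ for $r\le10$;
\item[(c)] $\ell(\cdot,jT)\le\Lambda e^{-\alpha L_j}$ on $M\setminus\phi_j(Y_{L_j})$;
\item[(d)] for $j\ge1$, the image of $\phi_j$ contains that of $\phi_{j-1}$, corresponding fronts are within $g(jT)$-distance $3$, and $\phi_j|Y_2$ is joined to $\phi_{j-1}|Y_2$ by an isotopy moving points by at most $1$.
\end{itemize}
We put $\xi_j=\eps_j^{-1}\Pi h_j\in\cE$, where $h_j$ is extended by zero.
\end{definition}

In (c), $\ell$ refers to the necks $\cN$ which form the closure of $M\setminus\phi_j(Y_2)$. By (d) they are products with a well defined marking by $\Gamma$. At points far from $\phi_j(Y_2)$, the function $\ell$ is unchanged if $j$ is changed by a bounded amount. If $\eta$ is small and $K$, $\Lambda$, $L_0$ are large, every metric (\ref{init}) is a chain of length $0$.

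By (a) and Shi's estimates, all derivatives of the curvature are uniformly bounded along chains. We shall repeatedly take sequences of chains with $L_m\to\infty$, keeping $K,\eta,T,\Lambda,\delta,A$ fixed. The symbol $o(1)$ refers to such sequences. By (b) and (c), there are two possibilities for a sequence of base points at time $mT$. If they stay in $\phi_m(Y_L)$ for a fixed $L$, the limit at that time is a component of $(Y,g_Y)$. If they leave every such set, Lemma \ref{neck} applies.

\begin{lemma}\label{curv}
For a suitable $K$ and all large $L_0$, the solution of a chain of length $m$ extends to $[0,(m+1)T]$ with $|Rm|<K$.
\end{lemma}

\begin{proof}
Let $K_1$ bound the curvature of $g_Y$ and of the initial metrics. Then $|Rm|\le2K_1$ on a fixed interval $[0,\theta_0]$. Take $K=2K_1+K_0/(1-e^{-\theta_0})+1$. If the lemma fails, there is a sequence of chains with $L_0\to\infty$, and a first time in $(mT,(m+1)T]$ at which $|Rm|=K$ at some point $x_i$. This time exceeds $\theta_0$. If the limit at $x_i$ at time $mT$ is a component of $Y$, the limit solution is static, so $K\le K_1$. Otherwise the limit is a model solution, and Lemma \ref{apriori} gives $K\le K_0/(1-e^{-\theta_0})$. Both are contradictions.
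\end{proof}

\begin{lemma}\label{front}
Let $\delta$ be small. Take a sequence of chains with $L_m\to\infty$ and points $x_i$ on a front of $\phi_m$. Then every limit solution at $x_i$, up to time $(m+1)T$, is the static solution $(\R\times N,g_C)$. The distance from $x_i$ to the other front of the same neck tends to infinity.
\end{lemma}

\begin{proof}
If $m$ is bounded, then $L_0\to\infty$. By (d), the fronts of $\phi_m$ are at bounded distance from those of $\phi_0$. So the limit of the initial metrics is $g_C$, and both assertions follow.

Suppose that $m\to\infty$, and shift time so that $mT$ becomes $0$. The limit $W$ is an ancient model solution. Let $D$ be the isometry of $(\R\times N,g_C)$ which adds $L_m$ to $s$ and acts on $N$ by a dilation. It conjugates $\Gamma$ to a lattice scaled by $e^{-\alpha L_m}$ on $\fh$ and by $e^{-2\alpha L_m}$ on $\fz$. Fix $j\ge0$. By (d), the corresponding front of $\phi_{m-j}$ stays at bounded distance from $x_i$. By (b), suitable lifts of $\phi_{m-j}\circ D$ subconverge in $C^{10}$ to a map
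$$\phi^j:(-\infty,-j]\times N\to W ,$$
which satisfies
\begin{equation}\label{lim}
\big|\nabla^r\big((\phi^j)^*g(-jT)-g_C\big)\big|\le\delta e^{H_0(s+j)/2},\qquad r\le9 .
\end{equation}
This map is a local diffeomorphism, equivariant for a homomorphism $N\to N'$. The homomorphism is therefore an isomorphism. Hence $\phi^j$ is an embedding onto a half-line of orbits, which we take to be the left one. The induced map on $\fn/\fz$ does not depend on $j$, since it sends $\log\gamma$ to the vector $X_\gamma$ of Lemma \ref{neck}(iii) with $\eps_i=e^{-\alpha L_m}$. We use the basis $X_{\gamma_1},\dots,X_{\gamma_k}$ to define $a$.

By (\ref{lim}), on the image of $\phi^j$ at time $-jT$ we have
$$a=-\alpha s+O(1),\qquad v=-H_0s+O(1),$$
uniformly in $j$. Since $H_0/2\ge\alpha$, the inequalities (\ref{H}) hold there, with $G_*$ the normalized shape of the cusp of $Y$. In particular $\min v(\cdot,-jT)\le H_0j+C$ for all $j$, whenever the minimum exists.

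Suppose that for some $j$ the other front of $\phi_{m-j}$ stays at bounded distance along a subsequence. The same argument then shows that $v\to+\infty$ at both ends of $W$. Lemma \ref{waist} gives $\min v(\cdot,-jT)\ge jT/4-C$ for all large $j$. This is impossible, because $T>4H_0$.

So the other front always recedes to infinity. Hence (c) applies to everything to the right of the image of $\phi^j$. It gives $|X_{\gamma_i}|\le\Lambda e^{\alpha j}$ there, and so $a\le\alpha j+\log\Lambda$ by Hadamard's inequality. Proposition \ref{liouville} now applies, with $C_0$ sufficiently large.
\end{proof}

Put $E=Ric+\frac12g$, so that $\partial_\tau g=-2E$. For any fixed $r$ and $\rho$ we obtain
\begin{equation}\label{E}
|\nabla^rE|=o(1)\quad\text{within distance $\rho$ of }\phi_m(Y_{L_m}),\quad\tau\in[mT,(m+1)T].
\end{equation}
Indeed, at bounded distance from a front this is Lemma \ref{front}. At points of $\phi_m(Y_{L_m})$ far from the fronts, (b) shows that the limit is Einstein at time $mT$, and hence static.

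We next extend $\phi_m$ beyond its fronts. Write $L=L_m$. In each end let $\Sigma=\phi_m(\{s=L-2\})$, and let $d_\Sigma$ be the $g(mT)$-distance from $\Sigma$ on the side of the neck. Let $\chi$ be a fixed cutoff function of $s-L$ which is $0$ for $s\le L-\frac32$, and is $1$ for $s\ge L-1$ and beyond the front. Put
$$U=(1-\chi)\,\phi_{m*}\partial_s+\chi\nabla d_\Sigma .$$
Define $\psi=\phi_m$ on $Y_{L-2}$. For $L-2\le s\le L+A+1$, let $\psi(s,y)$ be the image of $\phi_m(L-2,y)$ under the flow of $U$ for time $s-L+2$.

\begin{lemma}\label{ext}
For small $\delta$ and large $L_0$, the map $\psi:Y_{L+A+1}\to M$ is a smooth $\iota$-equivariant embedding. It is within distance $C\delta$ of $\phi_m$ on $Y_L$, and
$$\|\psi^*g(\tau)-g_Y\|_{C^6}\le C\delta\qquad\text{for }\tau\in[mT,(m+1)T].$$
The constant $C$ does not depend on $T$ or $A$.
\end{lemma}

\begin{proof}
By (\ref{E}) it suffices to treat $\tau=mT$, and by (b) it suffices to treat $s\ge L-2$. We pass to a limit as in Lemma \ref{front}. The limit space is $(\R\times N,g_C)$, and the lifts of $\phi_m\circ D$ converge to an equivariant map $\phi^0$ satisfying (\ref{lim}). The lifts of $\Sigma$ converge in $C^{10}$ to a horosphere.

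On any bounded range, the hypersurfaces parallel to $\Sigma$ are therefore $C^1$-close to the fibers in Lemma \ref{neck}. Since they carry the full fundamental group, they are graphs over a fiber, and they move monotonically along the neck. So $d_\Sigma$ is smooth on that range. The same argument applies to the hypersurfaces $\psi(\{s\}\times F)$, and different fronts are far apart. Thus $\psi$ is an embedding. The lifts of $\psi\circ D$ converge in $C^8$ to an equivariant map $\psi^0$.

In the limit, $\nabla d_\Sigma$ is the unit normal of the orbits. By (\ref{lim}) it differs from $\phi^0_*\partial_s$ by $O(\delta)$ in $C^8$. Hence, for $-2\le s\le0$, the map $\psi^0$ is $O(\delta)$-close to $\phi^0$, and $(\psi^0)^*g_C-g_C=O(\delta)$ in $C^7$. For $s\ge-\frac12$, the map $\psi^0$ follows the normal geodesics at unit speed. The horospheres have principal curvature $-2\alpha$ on $\fz$ and $-\alpha$ on its orthogonal complement. This complement is $\fh$, by $\iota$-equivariance. So for $s\ge-\frac12$,
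$$(\psi^0)^*g_C=ds^2+e^{-2\alpha s}\hat G_\fh+e^{-4\alpha s}\hat G_\fz ,$$
where $\hat G$ is constant and $O(\delta)$-close to the metric in (\ref{cusp}). The difference from $g_C$ is then $O(\delta)$ in $C^7$, uniformly in $s$. The lemma follows.
\end{proof}

Let $\cL=e^{H_0/2}e^{-TP}|_\cE$. It is symmetric, and its eigenvalues are at least $e^{1/2}$. The following is the inductive step.

\begin{proposition}\label{step}
The constants can be chosen so that every chain of length $m$ determines an embedding $\phi_{m+1}$, depending continuously on the chain, such that (a), (c), (d) hold for $m+1$ and
\begin{equation}\label{rec}
|\xi_{m+1}-\cL\xi_m|\le\eta/2 .
\end{equation}
If $|\xi_{m+1}|\le\eta$, then (b) holds as well, and we obtain a chain of length $m+1$.
\end{proposition}

\begin{proof}
Condition (a) is Lemma \ref{curv}. We divide the rest into four steps.

\smallskip
{\it Step 1: the new embedding.} Let $\chi_A$ be a fixed cutoff function of $s-L-A$, equal to $1$ for $s\le L+A$ and to $0$ near $s=L+A+1$ and beyond. For $\theta\in[0,T]$ define a metric on $Y$ by
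$$\hat g(\theta)=g_Y+\chi_A\big(\psi^*g(mT+\theta)-g_Y\big).$$
By Lemma \ref{ext}, $\|\hat g-g_Y\|_{C^6}\le C\delta$. The error $\mathcal R=\partial_\theta\hat g+2Ric(\hat g)+\hat g$ is supported in $\{L+A\le s\le L+A+1\}$, and $|\mathcal R|\le C\delta$. By (b) and (\ref{vol}),
\begin{equation}\label{data}
\|\hat g(0)-g_Y\|\le C\eps_m,\qquad\|\mathcal R\|\le Ce^{-H_0A/2}\eps_m .
\end{equation}

Let $f_\theta:(Y,\hat g(\theta))\to(Y,g_Y)$ be the harmonic map heat flow with $f_0=\mathrm{id}$. Writing $f=\exp V$, we get a parabolic system for the vector field $V$ with a source of size $O(\delta)$. The Schauder estimates are uniform on local covers of $Y$. So if $\delta$ is small in terms of $T$, the contraction principle gives a unique small solution on $[0,T]$, with $\|V\|_{C^5}\le C_T\delta$. Each $f_\theta$ is then an $\iota$-equivariant diffeomorphism. We define
$$\phi_{m+1}=\psi\circ f_T^{-1}|_{Y_{L+1}},\qquad h(\theta)=(f_\theta)_*\hat g(\theta)-g_Y .$$
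Thus $h_{m+1}=h(T)|_{Y_{L+1}}$, provided $A\ge5$. Condition (d) follows from Lemma \ref{ext} when $C_T\delta$ is small. Each operation in the construction depends continuously on its data in the $C^\infty$ topology.

\smallskip
{\it Step 2: the $L^2$ estimate.} We have $\|h\|_{C^4}\le C_T\delta$, and $h$ solves the Ricci--DeTurck equation
\begin{equation}\label{RD}
(\partial_\theta+P)h=Q(h)+f_*\mathcal R,\qquad|Q(h)|\le C\big(|h|^2+|\nabla h|^2+|h||\nabla^2h|\big).
\end{equation}
Integration by parts gives $\|\nabla h\|_{L^4}^2\le C\|h\|\sup|\nabla^2h|$. Hence $\|Q(h)\|\le C_T\delta\|h\|$. By (\ref{data}), Duhamel's formula and Gronwall's inequality, $\|h(\theta)\|\le C_T\eps_m$ and
\begin{equation}\label{duh}
\|h(\theta)-e^{-\theta P}h(0)\|\le C_T\big(\delta+e^{-H_0A/2}\big)\eps_m\le\tfrac14\eta\,\eps_{m+1}.
\end{equation}
The last inequality is arranged by the choice of $\delta$ and $A$.

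The unit vectors of $\cE$ have $L^2$ norm $o(1)$ on $\{s\ge L-2\}$. Since $h(0)=h_m$ on $Y_{L-2}$ and $h(T)=h_{m+1}$ on $Y_{L+1}$, we get
$$\Pi h(0)=\eps_m(\xi_m+o(1)),\qquad\Pi h(T)=\eps_{m+1}(\xi_{m+1}+o(1)).$$
Together with (\ref{duh}), this proves (\ref{rec}) for large $L_0$.

\smallskip
{\it Step 3: condition (b).} Suppose that $|\xi_{m+1}|\le\eta$. By (\ref{rec}), for $\theta\le T$,
$$\|e^{-\theta P}\Pi h(0)\|\le\|e^{-TP}\Pi h(0)\|\le2\eta\,\eps_{m+1}.$$
For $\theta\in[T-1,T]$, Lemma \ref{spec} and (\ref{data}) give
$$\|e^{-\theta P}(1-\Pi)h(0)\|\le Ce^{-\lambda(T-1)}\eps_m\le\eta\,\eps_{m+1}.$$
Here we choose $T$, which is legitimate because $C$ does not depend on $T$, $\delta$ or $A$. So $\|h(\theta)\|\le4\eta\eps_{m+1}$ on $[T-1,T]$.

On $Y_{L+3}$ the term $f_*\mathcal R$ vanishes. There (\ref{RD}) can be regarded as a homogeneous linear parabolic system for $h$. Its coefficients have uniform interior bounds in every $C^r$, because $h$ is small in $C^4$. Apply the interior estimates on a local cover of $B(y,1)$. The mean of $|h|^2$ over a small lifted ball is at most $C$ times its mean over $B(y,1)$. By (\ref{vol}), for $y\in Y_{L+1}$,
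\begin{equation}\label{ptw}
|\nabla^rh|(y,T)\le C_r\,e^{H_0s(y)/2}\sup_{[T-1,T]}\|h\|\le4C_r\eta\,\eps_{m+1}e^{H_0s(y)/2}.
\end{equation}
The constants $C_r$ depend only on $Y$ and $r$. We take $\eta\le\frac14$ so small that $4C_r\eta\le1$ for $r\le10$. Then (b) holds.

\smallskip
{\it Step 4: condition (c).} By (a) and (b), $e^{\alpha L_m}\ell\le C_T$ on the fronts of $\phi_m$ throughout $[mT,(m+1)T]$. Choose $\Lambda>e^\alpha C_T$. Suppose that (c) fails for a sequence of chains with $L_0\to\infty$. By (d), there are a basis element $\gamma$ and points $x_i\notin\phi_m(Y_{L_m})$ with
$$e^{\alpha L_m}\ell_\gamma(x_i,(m+1)T)>\Lambda e^{-\alpha}.$$
By (a) and (c), $\ell_\gamma(x_i,mT)$ is comparable to $e^{-\alpha L_m}$. So Lemma \ref{neck} gives a model solution on which $e^{\alpha L_m}\ell_\gamma\to|X|$ for some $X\in\fh$.

This solution has $q\le\frac13$. Indeed, if $m\to\infty$ it is ancient. If $m$ is bounded, then $\ell_\gamma(x_i,0)$ is comparable to $e^{-\alpha L_0}$. So $x_i$ is at bounded distance from a front of $\phi_0$, and the limit is the static cusp. In both cases $\square\log|X|\le-\frac13$ by Lemma \ref{evol}.

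The sets $M\setminus\phi_m(Y_{L_m})$ subconverge to a closed invariant set $\Omega$, whose boundary points are limits of points of the fronts. We have $|X|\le\Lambda$ on $\Omega$ at the initial time $mT$, and $|X|\le C_T$ on $\partial\Omega$ at all times. By the maximum principle, at the final time
$$|X|\le\max\{\Lambda e^{-T/3},C_T\}<\Lambda e^{-\alpha}\quad\text{on }\Omega .$$
This contradicts the choice of $x_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first find a chain of infinite length. If $\cE=0$, Proposition \ref{step} shows that every initial metric (\ref{init}) gives one, and these metrics form an open set. By Lemma \ref{spec} this covers the hyperbolic case.

In general take $p=0$ in (\ref{init}), so that $\xi_0=\xi$. Let $\cB_0$ be the ball $\{|\xi|\le\eta\}$ in $\cE$. Inductively, $\xi_{j+1}$ is a continuous function on the closed set $\cB_j$, and we put
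$$\cB_{j+1}=\{\xi\in\cB_j:|\xi_{j+1}|\le\eta\}.$$
Each $\xi\in\cB_j$ gives a chain of length $j$. By (\ref{rec}) and Tietze's theorem, $e_j=\xi_{j+1}-\cL\xi_j$ extends from $\cB_j$ to a continuous map on $\cB_0$ with $|e_j|\le\eta/2$; if $\cB_j$ is empty we take $e_j=0$. Since $\sum_{j\ge1}\|\cL^{-j}\|\le(e^{1/2}-1)^{-1}<2$, the continuous map
$$\xi\longmapsto-\sum_{j\ge0}\cL^{-j-1}e_j(\xi)$$
sends $\cB_0$ to itself. Let $\xi$ be a fixed point, given by Brouwer's theorem. By induction on $j$,
$$\xi_j=-\sum_{i\ge j}\cL^{j-i-1}e_i(\xi),\qquad|\xi_j|\le\eta,\qquad\xi\in\cB_j .$$
So $\xi$ gives a chain of infinite length.

Fix such a chain, and put $\Phi_\tau=\phi_j$ for $\tau\in[jT,(j+1)T)$. Then (1.2.1) is (a), and (1.2.2) follows from (\ref{ptw}) and (\ref{E}). By (b), (\ref{E}) and dominated convergence, the volume of the image of $\Phi_\tau$ tends to $\Vol(Y)$. By (d) its complement is a union of necks. It remains to show that their volume tends to zero.

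For $\tau\in[jT,(j+1)T]$, let $D(\tau)$ be the distance across a neck between the two fronts of $\phi_j$. By (d), passing from $\phi_j$ to $\phi_{j+1}$ does not increase $D$. Let $\sigma$ be a shortest geodesic across the neck. Its length changes at the rate $-\int E(\dot\sigma,\dot\sigma)$. As $\tau\to\infty$, subsegments of $\sigma$ of bounded length converge to normal segments in ancient model solutions. On such a segment, (\ref{ric}) and Lemma \ref{apriori} give
$$-\int E(\nu,\nu)=\int\big(H'+|B|^2-\tfrac12\big)\le2\sup|H|\le\sqrt{2n}.$$
Cutting $\sigma$ into pieces of length at most $r$, we find that for every $r$ and all large $\tau$,
$$\frac{d^+}{d\tau}D\le(\sqrt{2n}+1)\Big(\frac Dr+1\Big).$$
Hence $D(jT)=e^{o(j)}$. By Lemma \ref{neck}(i) and (c), at time $jT$ the neck is covered by at most $D(jT)+2$ balls of radius $2$, each of volume at most $\Lambda e^{-\alpha L_j}$. So its volume tends to zero. By (a) the same holds at intermediate times. This proves (1.2.3).

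Finally, $\Vol(M,g(\tau))^{-2/n}g(\tau)$ solves (\ref{nrf}) in the time $t=\int\Vol(M,g(\tau))^{-2/n}d\tau$. Since the volume has a positive limit, this solution exists for all $t\ge0$ and has bounded curvature.
\end{proof}

\section{Proof of Theorem 1.5}

We first dispose of the corollaries.

\begin{proof}[Proof of Corollaries \ref{hyp} and \ref{noE}]
Corollary \ref{hyp} is Theorem \ref{main} for real hyperbolic $Y$, where $\iota=\mathrm{id}$. For Corollary \ref{noE}, let $M$ be the double of a non-compact finite volume hyperbolic $4$-manifold with torus cusps. The Gauss--Bonnet formula gives $\chi(M)>0$. By \cite[Theorem 1]{Di}, $M$ has no Einstein metric. Its fundamental group is infinite, so it has no shrinking soliton. The solutions of Corollary \ref{hyp} do not collapse, by (1.2.2).
\end{proof}

For Theorem \ref{sc} we use the sextic surface studied by Fu, Hein and Jiang \cite{FHJ}. Let $F_d=Z_1^d+Z_2^d+Z_3^d$, and put
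$$S=\{Z_0^3F_3+F_6=0\}\subset\mathbb{CP}^3 .$$
Its only singular point is $p=[1:0:0:0]$. Let $Y=S\setminus\{p\}$, and let $\iota$ exchange $Z_1$ and $Z_2$.

\begin{lemma}\label{KE}
$Y$ carries a K\"ahler metric with which it is an Einstein manifold with one cusp of complex type, in the sense of Definition \ref{def}.
\end{lemma}

\begin{proof}
Let $z_i=Z_i/Z_0$ and $w_i=z_i(1+z_i^3)^{1/3}$. These coordinates identify the germ $(S,p)$, $\iota$-equivariantly, with the cone $\{w_1^3+w_2^3+w_3^3=0\}$ over an elliptic curve. Let $\mathbf h$ be the Hermitian metric on the tautological bundle of this curve whose curvature form is translation invariant. The K\"ahler form $-3i\partial\bar\partial\log(-\log\mathbf h)$ on the punctured cone is a complex hyperbolic cusp, whose cross-sections are the level sets of $\mathbf h$.

By Kobayashi \cite{K}, $Y$ has a complete K\"ahler--Einstein metric with $Ric=-g$, and this metric is unique. By Datar--Fu--Song \cite[Theorem 1.4]{DFS}, its difference from the cusp metric tends to zero at $p$ together with all derivatives; see also \cite[\S2]{FHJ}. We multiply it by $2$ to obtain $g_Y$.

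By uniqueness, $\iota$ is an isometry. It preserves $\mathbf h$ and commutes with scalar multiplication on the cone. On the elliptic curve it is a non-trivial holomorphic involution with fixed points, so its differential is $-1$. Hence it acts on the cross-sections as a half-turn.
\end{proof}

\begin{lemma}\label{pi1}
$Y$ is simply connected.
\end{lemma}

\begin{proof}
The smooth plane curves $\{F_3=0\}$ and $\{F_6=0\}$ meet where $[Z_1^3:Z_2^3:Z_3^3]=[1:\zeta:\zeta^2]$, with $\zeta$ a primitive cube root of unity. These are $18$ distinct points, so the union of the two curves is nodal. Let $\mathcal U\subset\mathbb{CP}^2$ be its complement. By the theorem of Zariski, Fulton and Deligne \cite{De}, $\pi_1(\mathcal U)$ is abelian. It is generated by meridians $\mu_3$ and $\mu_6$ of the two curves.

Over $\mathcal U$, the projection of $Y$ from $p$ is the connected cyclic triple cover $Z_0^3=-F_6/F_3$. Its monodromy sends $\mu_6$ to $1$ and $\mu_3$ to $-1$ in $\Z/3$. So the fundamental group of this cover is generated by $3\mu_6$ and $\mu_3+\mu_6$. The cover is Zariski open in $Y$, so this group surjects onto $\pi_1(Y)$.

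The class $3\mu_6$ is a meridian of the curve $\{Z_0=0\}\subset Y$. Each node gives a line through $p$ contained in $S$. At a general point of such a line, $F_3$ and $F_6$ both vanish to first order on $Y$. So a meridian of the line represents $\mu_3+\mu_6$. Both generators are therefore trivial in $\pi_1(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sc}]
Let $M$ be the double of $Y$, truncated along its cusp. It is a closing of $Y\sqcup Y$. By Lemma \ref{KE} and Theorem \ref{main}, it carries a non-singular solution which converges to two copies of $(Y,g_Y)$, up to scale, with no loss of volume. By Lemma \ref{pi1} and van Kampen's theorem, $M$ is simply connected. So the infinite nilpotent fundamental group of the cusp cross-section maps trivially to $\pi_1(M)$.

A smooth sextic has Euler characteristic $108$, and the Milnor fiber of $p$ has Euler characteristic $9$. Hence $\chi(Y)=99$ and $b_2(M)=196$. Since $K_Y=\mathcal O(2)|_Y$, the manifold $Y$ is spin. Its double $M$ is then spin and has signature zero. By Freedman's theorem \cite{Fr}, $M$ is homeomorphic to $\#98(S^2\times S^2)$.
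\end{proof}

\end{document}
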